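\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathds 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\gS}{\mathfrak S}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\gt}{\gamma_\triangle}
\newcommand{\sw}{\mathsf w}
\renewcommand{\phi}{\varphi}
\newcommand{\jp}[1]{\langle #1\rangle}
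\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mtr}{\operatorname{\underline{tr}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\msum}{\mathop{\underline{\sum}}}
\newcommand{\miint}{\fint\!\!\int}

\begin{document}

\begin{center}
\Large\textbf{Wigner crystallization in the two-dimensional\\ Hartree-Fock model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the Hartree-Fock model for spinless electrons in a plane, with the repulsion $1/|x|$ and a uniform neutralizing background. We prove that this system crystallizes at low density. Among all periodic density matrices, whatever their period, the energy per electron has a unique minimizer up to rigid motions. It is a projector with the periods of the triangular lattice, one electron per cell and a gap at the Fermi level. The same state describes the thermodynamic limit of finite systems, on which no periodicity is imposed. The proof starts from the recently constructed sharp linear programming bounds for Gaussian energies in the plane.
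\end{abstract}

\section{Introduction}

Hartree-Fock calculations for extended systems are nearly always done with a period fixed in advance. Our aim is to justify this practice for a system whose Hamiltonian has no preferred period at all, the dilute two-dimensional electron gas.

A state of Hartree-Fock theory is a \emph{density matrix}, that is, an operator $0\le\gamma\le1$ on the one-particle space. For a molecule, a minimizer is a projector \cite{Lieb} and its last shell is filled \cite{BLLS}. For a crystal, Catto, Le Bris and Lions \cite{CLL} defined a periodic functional and showed that it has a minimizer. Ghimenti and Lewin \cite{GL} then proved that this minimizer is a spectral projector of its own mean-field operator. In both papers $\gamma$ is required to have the period of the nuclei. When the exchange term is dropped the energy is convex, and this is used in \cite{CLL} to identify the periodic model with the thermodynamic limit. With exchange the question was left open, since a state with a larger period, or with none, could have a lower energy.

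In the electron gas the nuclei are replaced by a uniform background, so that any period has to appear spontaneously. Wigner \cite{Wigner} predicted in 1934 that the electrons form a lattice at low density. In Hartree-Fock theory the uniform fluid is unstable \cite{Overhauser}, although very little energy can be gained at high density \cite{GHL}. Computations in the plane find a triangular crystal at low density \cite{TTN,BDDH}. We know of no proof that the ground state of this model is periodic. Quantum Wigner crystals have been constructed in one dimension \cite{BrL,JJ}. Blanc and Lewin \cite{BL} raised the general question of whether a classical crystal survives a small kinetic energy.

The classical problem in the plane has been settled only recently. Sharp auxiliary functions for the linear programming bound of Cohn and Kumar \cite{CK} were constructed for all Gaussians in \cite{OAI1,OAI2}. By \cite{PS}, the triangular lattice then minimizes the Coulomb energy. Uniqueness for Gaussians is discussed in \cite{FP}. Muratov and Simon \cite{MS} have announced a different proof for the potential $1/|x|$, with uniqueness and rigidity estimates. In three dimensions, the body-centered cubic lattice is known to be the best Bravais lattice \cite{MN}, but crystallization is open.

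\medskip

We prove here that the Hartree-Fock ground state of the planar gas is, at every sufficiently low density, \emph{exactly periodic}. Up to a rigid motion it is
\begin{equation}
\gt=\sum_{n\in\Lambda}\kb{\psi(\cdot-n)}{\psi(\cdot-n)}=\chi_{(-\infty,\mu)}(H_{\gt}),
\end{equation}
where $\Lambda$ is the triangular lattice and $\mu$ lies in a gap of the mean-field operator $H_{\gt}$. The threshold on the density does not depend on the size of the system.

Such a statement cannot be read off from an expansion of the energy, because any error proportional to the area leaves room for a positive density of defects. Every quantum correction has to be bounded by a small multiple of the energy that the state loses by not being the crystal. We first obtain such a bound for a slightly modified functional, whose minimizer has compactly supported orbitals. We then restore tunnelling with a unitary operator adapted to the competing state.

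\section{Model and main result}

As in \cite{GL}, we work without spin. In other words, the gas is fully polarized.

\subsection{Notation}

We identify $\R^2$ with $\C$, write $\jp x=(1+|x|^2)^{1/2}$ and use the Fourier transform $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. The Coulomb potential $w(x)=|x|^{-1}$ satisfies $\widehat w=w$. The triangular lattice of density one is
$$\Lambda=a(\Z+e^{i\pi/3}\Z),\qquad a=(4/3)^{1/4}.$$
Its dual is $\Lambda^*=i\Lambda$, and its Voronoi cell is a regular hexagon $\mathsf H$ of area one.

Let $\cG$ be the group of rigid motions $\bx=(x,\omega):z\mapsto x+\omega z$, with $|\omega|=1$. We identify $n\in\Lambda$ with $(n,1)$ and call $C_6$ the group of rotations by multiples of $\pi/3$. We set $f_\bx=f\circ\bx^{-1}$, and we write $\gamma^\bx$ for the image of an operator $\gamma$ under $\bx$.

Let $\cL$ be any lattice, with unit cell $\Gamma$. For $\cL$-periodic objects, $\fint$, $\msum$ and $\mtr$ denote the integral, sum and trace per unit area. For instance
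$$\miint=\frac1{|\Gamma|}\int_\Gamma dx\int_{\R^2}dy,\qquad \mtr A=\frac{\tr(\1_\Gamma A\1_\Gamma)}{|\Gamma|},\qquad \|A\|_2^2=\mtr(A^*A).$$
The operator norm is $\|A\|$ and the usual Hilbert-Schmidt norm is $\|A\|_{\gS_2}$. The Fourier coefficients of a periodic measure $\rho$ are $c_k(\rho)=\fint e^{-2\pi ik\cdot x}d\rho$, for $k\in\cL^*$.

\subsection{The Hartree-Fock functional of the electron gas}

Let $\cP_\cL$ be the set of operators $0\le\gamma\le1$ on $L^2(\R^2)$ which commute with the translations of $\cL$ and satisfy $\mtr\gamma=1$ and $\mtr(-\Delta\gamma)<\infty$. The variational set is the union over \emph{all} lattices,
$$\cP_{\rm per}=\bigcup_\cL\cP_\cL .$$
With $\rho_\gamma(x)=\gamma(x,x)$, the energy per electron is
\begin{equation}
\cE(\gamma)=h^2\mtr(-\Delta\gamma)+\frac12\sum_{k\in\cL^*\setminus\{0\}}\frac{|c_k(\rho_\gamma)|^2}{|k|}-\frac12\miint\frac{|\gamma(x,y)|^2}{|x-y|}.
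\label{energy}
\end{equation}
This is the planar version of the functional of \cite{CLL,GL}, with a uniform background. Lengths have been scaled so that the density is one. In atomic units, the energy per electron at density $\varrho$ is $\sqrt\varrho\,\cE$ with $h^2=\sqrt\varrho/2$, so that low density means small $h$. The mean-field operator is
$$H_\gamma=-h^2\Delta+w*(\rho_\gamma-1)-\frac{\gamma(x,y)}{|x-y|}.$$
All the terms of \eqref{energy} are finite, because
\begin{equation}
\fint\rho_\gamma^2\le C\mtr(-\Delta\gamma)\quad(0\le\gamma\le1),\qquad w\le -t\Delta+C/t\quad(t>0).
\label{LT}
\end{equation}
The first bound is the Lieb-Thirring inequality \cite{LT}, applied after localization in a large box.

We also consider finite systems. Let $\Omega$ be a bounded Lipschitz domain of area one and $\Omega_N=\sqrt N\,\Omega$. For $0\le\gamma\le1$ with $\tr\gamma=N$ and finite kinetic energy, we set
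$$\cE_N(\gamma)=h^2\tr(-\Delta\gamma)+\frac12\iint\frac{(\rho_\gamma-\1_{\Omega_N})(x)(\rho_\gamma-\1_{\Omega_N})(y)-|\gamma(x,y)|^2}{|x-y|}\,dx\,dy,$$
and we call $I_N$ the infimum of $\cE_N$.

\subsection{Periodicity and uniqueness of the ground state}

We use the following result, which is Theorem 1.2 of \cite{OAI1}.

\begin{thm}[Sharp Gaussian minorants \cite{OAI1,OAI2}]\label{thm_LP}
Let $\alpha>0$ and $k_\alpha(x)=e^{-\pi\alpha|x|^2}$. There is a real radial Schwartz function $f_\alpha$ on $\R^2$ such that $f_\alpha\le k_\alpha$ and $\widehat f_\alpha\ge0$ everywhere, $f_\alpha=k_\alpha$ on $\Lambda\setminus\{0\}$, and $\widehat f_\alpha=0$ on $\Lambda^*\setminus\{0\}$.
\end{thm}

Its proof is computer-assisted, and a Lean formalization of the statement accompanies \cite{OAI1}. We need nothing about the way $f_\alpha$ is constructed. Our main result reads as follows.

\begin{thm}[Crystallization]\label{thm_main}
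There is $h_0>0$ such that, for every $0<h<h_0$, there exists $\gt\in\cP_\Lambda$ with the following properties.
\begin{enumerate}
\item[(i)] $\gt=\sum_{n\in\Lambda}\kb{\psi_n}{\psi_n}$, where $\psi$ is real and $C_6$-invariant, its translates $\psi_n$ are orthonormal, and $\int_{|x|>h^{1/3}}\psi^2=O(h^\infty)$. Moreover $\gt=\chi_{(-\infty,\mu)}(H_{\gt})$, with $\mu$ in a spectral gap of length at least one.
\item[(ii)] $\cE(\gamma)\ge\cE(\gt)$ for all $\gamma\in\cP_{\rm per}$, with equality if and only if $\gamma=\gt^\bx$ for some $\bx\in\cG$.
\item[(iii)] Define the local distance to the crystal by
$$\dist_R(\gamma,z)=\min_{\bx\in\cG}\big\|\1_{B(z,R)}(\gamma-\gt^\bx)\1_{B(z,R)}\big\|_{\gS_2}.$$
For every $R>0$ there is a constant $C_{R,h}$ such that
$$\forall\gamma\in\cP_{\rm per},\qquad\fint\dist_R(\gamma,z)^2\,dz\le C_{R,h}\big(\cE(\gamma)-\cE(\gt)\big).$$
\end{enumerate}
\end{thm}

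Neither $h_0$ nor $C_{R,h}$ depends on the period of $\gamma$. This allows us to remove periodicity altogether.

\begin{thm}[Thermodynamic limit]\label{thm_limit}
Let $0<h<h_0$. Then $I_N/N\to\cE(\gt)$. If $\cE_N(\gamma_N)=I_N+o(N)$, then for every $R>0$
$$\lim_{N\to\infty}\frac1N\int_{\Omega_N}\dist_R(\gamma_N,z)^2\,dz=0.$$
\end{thm}

\begin{remark}
Some restriction on $h$ is needed. A state as in (i) has rank one in each Bloch fiber, so its kinetic energy is at least that of the filled Brillouin zone. For large $h$ the Fermi disc does better.
\end{remark}

The theorems concern the Hartree-Fock model in the plane. They say nothing about dimension three, about magnetic order, or about the many-body ground state, and the proof gives no value for $h_0$.

We prove Theorem \ref{thm_main} in Section \ref{sec_main} and Theorem \ref{thm_limit} in Section \ref{sec_limit}.

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

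The positive constants $c$ and $C$ do not depend on $h$, on the period or on the state. The symbols $o(1)$ and $O(h^\infty)$ refer to $h\to0$ and are uniform in the period and the state.

\subsubsection*{Step 1. \textit{Splitting of the Coulomb potential.}}

We first show that any function as in Theorem \ref{thm_LP} has a nondegenerate contact on the circle $|x|=a$ when $\alpha$ is large. Strict inequality inside this circle was noted in \cite{FP} for the explicit certificates.

\begin{lemma}\label{lem_contact}
There are $\alpha_0\ge1$ and a radial $\theta\in C_c^\infty(B(0,3/2))$, with $0\le\theta\le1$ and $\theta=1$ near $\overline{B(0,a)}$, such that the following holds. Set $\kappa=(a^2-|x|^2)\theta$ and $q=\kappa^2$. Then for all $\alpha\ge1$
$$f_\alpha\le m_\alpha:=\min\big\{C\alpha e^{-\pi\alpha a^2},\ k_\alpha-c\,\1_{[\alpha_0,2\alpha_0]}(\alpha)\,q\big\}.$$
\end{lemma}

\begin{proof}
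Drop the index $\alpha$ and put $\mathsf k=e^{-\pi\alpha a^2}$. On $\Lambda\setminus\{0\}$ we have $\nabla f=\nabla k$ and $\Delta f\le\Delta k$. On $\Lambda^*\setminus\{0\}$ we have $\nabla\widehat f=0$. Poisson's formula for $f$, $x\cdot\nabla f$ and $\Delta f$ gives
\begin{equation}
\widehat f(0)-f(0)=\sum_{n\ne0}k(n),\quad 2\widehat f(0)=-\sum_{n\ne0}n\cdot\nabla k(n),\quad -\Delta f(0)\le\sum_{n\ne0}\Delta k(n).
\label{Poisson}
\end{equation}
Hence $|f|\le\int\widehat f\le C\alpha\mathsf k$ and $\int|\xi|^2\widehat f\le C\alpha^2\mathsf k$. Since $\widehat f$ is radial and nonnegative, the bound $|J_0(t)|\le t^{-1/2}$ on the Bessel function and H\"older's inequality yield
$$|\Delta f(x)|\le C\int|\xi|^{3/2}\widehat f(\xi)\,d\xi\le C\alpha^{7/4}\mathsf k\qquad\text{for }|x|\ge1/2.$$
For $\alpha\ge\alpha_0$ large, we deduce that $\Delta(k-f)\ge c\alpha^2\mathsf k$ when $1/2\le|x|\le a+1/\alpha$. The radial function $k-f$ vanishes together with its derivative at $|x|=a$. It is therefore at least $c\alpha^2\mathsf k(|x|-a)^2$ on this annulus. For $|x|\le1/2$ we have $k-f\ge e^{-\pi\alpha/4}-C\alpha\mathsf k\ge e^{-\pi\alpha/4}/2$. It remains to choose $\theta$ supported in $|x|\le a+1/(2\alpha_0)$.
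\end{proof}

Write $w=w_<+w_>$ with
$$w_<=\int_0^1k_\alpha\frac{d\alpha}{\sqrt\alpha},\qquad w_>=\int_1^\infty k_\alpha\frac{d\alpha}{\sqrt\alpha}.$$
Then $0\le w_<\le w_<(0)=2$ and $\widehat{w_<}=w_>$. By Lemma \ref{lem_contact}, there are $A,c_1>0$ such that $\int_1^\infty m_\alpha\alpha^{-1/2}d\alpha\le\min(A,w_>-c_1q)$. We fix a smooth radial function $w_\flat$, equal to a constant $\sw$ on some disc $B(0,r_1)$, with
$$\min(w,\ A+2+c_1\max q)\le w_\flat\le w,$$
and we define
$$w_s=w-w_\flat,\qquad W_0=w_\flat-w_<=w_>-w_s,\qquad W=W_0+\widehat{W_0}.$$
The function $w_s\ge0$ is supported in $|x|\le1/2$. The functions $W_0\ge0$ and $W$ are in the Schwartz class, and
\begin{equation}
w_\flat=W+\widehat{w_s},\qquad w_1:=\widehat{w_\flat}=W+w_s,\qquad W_0\ge c_1q+\int_1^\infty m_\alpha\frac{d\alpha}{\sqrt\alpha}.
\label{split}
\end{equation}
In the next lemma, $g$ plays the role of a pair correlation and $S$ that of a structure factor.

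\begin{lemma}\label{lem_classical}
Let $g$ and $S$ be nonnegative even tempered measures such that the Fourier transform of $g+\delta_0$ is $S+\delta_0$. Then
$$\int W\,dg\ge\sum_{n\in\Lambda\setminus\{0\}}W(n)+c_1\int q\,d(g+S).$$
\end{lemma}

\begin{proof}
For an even Schwartz function $f$ we have $\int f\,dg=\widehat f(0)-f(0)+\int\widehat f\,dS$, and the same holds with $g$ and $S$ exchanged. By \eqref{Poisson}, this gives $\int m_\alpha\,d(g+S)\ge2\sum_{n\ne0}k_\alpha(n)$. Integrating in $\alpha$ and using \eqref{split}, we find
$$\int(W_0-c_1q)\,d(g+S)\ge2\sum_{n\ne0}W_0(n).$$
Finally $\int W\,dg=\int W_0\,d(g+S)+W_0(0)-\widehat{W_0}(0)$, while Poisson's formula gives $\sum_{n\ne0}W(n)=2\sum_{n\ne0}W_0(n)+W_0(0)-\widehat{W_0}(0)$.
\end{proof}

From now on we work with a functional whose direct term has short range. For any periodic $\gamma$, not necessarily of trace one, we put
$$\cF(\gamma)=h^2\mtr(-\Delta\gamma)+\cB(\gamma)-\frac\sw2,$$
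$$\cB(\gamma)=\frac12\miint\Big(w_1(x-y)\rho_\gamma(x)\rho_\gamma(y)-w(x-y)|\gamma(x,y)|^2\Big).$$
Its derivative is $F_\gamma=-h^2\Delta+\Sigma(\gamma)$, where $\Sigma(\gamma)=w_1*\rho_\gamma-w(x-y)\gamma(x,y)$. On $\cP_{\rm per}$ we have $\cE-\cF=\frac12\sum_{k\ne0}w_s(k)|c_k(\rho_\gamma)|^2$, and $w_s$ vanishes on $\Lambda^*\setminus\{0\}$. Therefore
\begin{equation}
\cE\ge\cF\ \text{ on }\cP_{\rm per},\qquad \cE=\cF\ \text{ and }\ F_\gamma=H_\gamma+\sw\ \text{ on }\cP_\Lambda .
\label{EF}
\end{equation}
It is thus enough to prove Theorem \ref{thm_main} with $\cF$ in place of $\cE$.

\subsubsection*{Step 2. \textit{Rigidity of point configurations.}}

A \emph{configuration} is a periodic set $X\subset\R^2$ whose points are at distance at least $1/6$ from each other. With $\delta_X=\sum_{x\in X}\delta_x$ and $\lambda_X=\fint\delta_X$, we define
$$\cD(X)=\msum_{x\in X}\sum_{y\ne x}q(x-y)+\fint\big|\widehat\kappa*(\delta_X-1)\big|^2+|\lambda_X-1|.$$
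For $x\in X$, let $d(x)$ be the least $t\le1/10$ such that $X\cap B(x,3/2)$ consists of $x$ and of six points lying within $t$ of the six vertices of a regular hexagon of center $x$ and radius $a$. If there is no such $t$, let $d(x)=1/10$.

\begin{lemma}\label{lem_rigid}
We have $\msum_{x\in X}d(x)^2\le C\cD(X)$.
\end{lemma}

\begin{proof}
Let $Z$ be a set, periodic or not, with mutual distances at least $a$ and such that $\widehat\kappa*(\delta_Z-1)=0$. We claim that $d\equiv0$ on $Z$.

Since $\kappa(0)\ne0$, the set $Z$ has no large holes, and its Voronoi cells $V_z$ have bounded diameter. The classical local form of Thue's theorem \cite{FT} states that $|V_z|\ge1$, with equality only for a regular hexagon of inradius $a/2$ centered at $z$. In that case $d(z)=0$. We need the quantitative version
\begin{equation}
|V_z|\ge1+c\,d(z).
\label{Thue}
\end{equation}
By compactness it suffices to prove this for small $d(z)$. Let the six neighbors be at distances $a+t_j$, with $t_j\ge0$, and put $t=\sum t_j$. Tangential displacements do not change the area to first order, so $|V_z|\ge1+ct-Cd(z)^2$. Consecutive neighbors are at distance at least $a$, so the six angles at $z$ are at least $\pi/3-Ct$. Since these angles add up to $2\pi$, we get $d(z)\le Ct$. This proves \eqref{Thue}.

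Let $\chi$ be the convolution of $\jp x^{-3}$ with a nonnegative Schwartz function of integral one whose Fourier transform has compact support. Then $\chi$ is comparable to $\jp x^{-3}$ and $|\nabla^j\chi|\le C\chi$ for $j\le3$. Put $\chi_R=\chi(\cdot/R)$. Because $\widehat{\delta_Z}=\delta_0$ near the origin, we have $\sum_z\int_{z+\mathsf H}\chi_R=\int\chi_R$ for large $R$. The moments of order one and two of $\mathsf H$ are invariant under rotations, and they differ from those of $V_z-z$ by $O(d(z))$. A Taylor expansion gives
$$0=\sum_{z\in Z}\Big(\int_{V_z}\chi_R-\int_{z+\mathsf H}\chi_R\Big)\ge\sum_{z\in Z}\chi_R(z)\Big(\Big(c-\frac CR\Big)d(z)-\frac C{R^3}\Big).$$
Hence $\sum_z\chi_R(z)d(z)\le C/R$, and the claim follows as $R\to\infty$. In particular $Z$ is a rigid copy of $\Lambda$.

Now let $X$ be a configuration and
$$\cD_R(x)=\sum_{y\ne y'\in X\cap B(x,R)}q(y-y')+\int_{B(x,R)}|\widehat\kappa*(\delta_X-1)|^2 .$$
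For each $\eta>0$ there is $R\ge2$, independent of $X$, such that $\cD_R(x)\le1/R$ implies $d(x)\le\eta$. Otherwise a local limit of recentered configurations would contradict the claim. If $d(x)\le\eta$ and $\eta$ is small, the six triangles around $x$ depend in a Lipschitz way on their side lengths, whence $d(x)^2\le C\cD_R(x)$. If $d(x)>\eta$, the same bound holds because $\cD_R(x)>1/R$. We conclude by summing over $x$.
\end{proof}

Orbitals are not radial, so we need local orientations. Let $\Psi(x)=\sum_{y\in X}\theta(y-x)(y-x)^6\in\C$. A \emph{framing} of $X$ is a periodic choice of elements $\bx=(x,\omega_x)\in\cG$, $x\in X$, such that
\begin{equation}
\omega_x^6=\Psi(x)/|\Psi(x)|\qquad\text{whenever }|\Psi(x)|\ge1.
\label{framing}
\end{equation}
For a function $\Phi$ on $\cG$ with values in a Banach space, we put
$$\|\Phi\|_\cG=\max_{j\le2}\ \sup_{\by=(y,\omega)}\jp y^{12}\|\nabla^j\Phi(\by)\|,\qquad \Phi^X(\bx)=\sum_{y\in X}\Phi(\bx^{-1}\by)-\sum_{n\in\Lambda}\Phi(n).$$
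The quantity $\Phi^X$ is of first order in the strain. The next lemma says that its mean is of second order. Discrete null Lagrangians of this kind are familiar in classical crystallization \cite{FrT,Theil,MS}.

\begin{lemma}[Pair sums]\label{lem_pair}
Let $X$ be a framed configuration. If $\Phi$ is invariant under right multiplication by $C_6$, then
\begin{equation}
\msum_{x\in X}\|\Phi^X(\bx)\|^2\le C\|\Phi\|_\cG^2\,\cD(X).
\label{pair1}
\end{equation}
If $\Phi$ is real and invariant under multiplication by $C_6$ on both sides, then
\begin{equation}
\Big|\msum_{x\in X}\Phi^X(\bx)\Big|\le C\|\Phi\|_\cG\,\cD(X).
\label{pair2}
\end{equation}
\end{lemma}

\begin{proof}
Write $\cD=\cD(X)$ and $d_*(x)^2=\sum_y\jp{y-x}^{-4}d(y)^2$. Then $d_*\le C$ and, by Lemma \ref{lem_rigid}, $\msum d_*^2\le C\cD$. Let $\mathbf X\subset\cG$ be the union of the cosets $\bx C_6$, so that each point carries six frames.

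Say that $n\in\Lambda$ is \emph{visible} from $x$ if $\jp n^4d_*(x)\le c_0$, with $c_0$ a small constant. In that case, for $\bx\in\mathbf X$ above $x$, there is a unique $T_n\bx\in\mathbf X$ such that
$$\bx^{-1}T_n\bx=(n+u_n(\bx),e^{i\vartheta_n(\bx)}),\qquad|u_n(\bx)|+|\vartheta_n(\bx)|\le C\jp n^4d_*(x)\le\tfrac1{100}.$$
Indeed, when $d(y)$ is small, \eqref{framing} aligns the frames at $y$ with its six bonds up to $O(d(y))$. Two neighbors share a bond, so their frames are aligned with each other. Follow a lattice path of length $O(\jp n)$ from $0$ to $n$. At each point encountered we have $d\le C\jp n^2d_*(x)$. The errors add up to $C\jp n^3d_*(x)$ in the angle and to $C\jp n^4d_*(x)$ in the position. Uniqueness follows from the separation of the points. We set $u_n=\vartheta_n=0$ when $n$ is not visible.

The covering radius of $\Lambda$ is less than $0.7$, and no other point of $X$ lies within $0.9$ of a point where $d$ is small. Hence every $y\in X$ with $\jp{y-x}^4d_*(x)$ small enough is of the form $T_n\bx$. The remaining points $y$ and the invisible $n$ contribute $O(\|\Phi\|_\cG d_*(x)^2)$ to $\Phi^X$. By Taylor's formula,
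\begin{equation}
\Phi^X(\bx)=\sum_{n}\big(\nabla_y\Phi(n)\cdot u_n(\bx)+\partial_\vartheta\Phi(n)\vartheta_n(\bx)\big)+O\big(\|\Phi\|_\cG\,d_*(x)^2\big).
\label{Taylor}
\end{equation}
This proves \eqref{pair1}.

For \eqref{pair2} we may average over the six frames. Put $[u_n]=\frac16\msum_{\bx\in\mathbf X}u_n(\bx)$ and define $[\vartheta_n]$ in the same way. Rotating the frames shows that
$$[u_{\omega n}]=\omega[u_n],\qquad[\vartheta_{\omega n}]=[\vartheta_n]\qquad\text{for }\omega^6=1 .$$
Let $e\in\Lambda$ with $|e|=a$. If $\jp n^4d_*(x)$ is small enough, then $T_{e+n}\bx=T_nT_e\bx$, and
\begin{align*}
\vartheta_{e+n}(\bx)&=\vartheta_e(\bx)+\vartheta_n(T_e\bx),\\
u_{e+n}(\bx)&=u_e(\bx)+u_n(T_e\bx)+in\,\vartheta_e(\bx)+O(\jp n^4d_*(x)^2).
\end{align*}
The values of $d_*$ at neighboring points are comparable, and $T_{-e}$ inverts $T_e$. Thus $T_e$ is injective on the set of these $\bx$, and its range contains all frames for which $\jp n^4d_*$ is below a smaller constant. The frames left out have density $O(\jp n^8\cD)$. Averaging, we obtain
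$$[\vartheta_{e+n}]=[\vartheta_e]+[\vartheta_n]+O(\jp n^8\cD),\qquad[u_{e+n}]=[u_e]+[u_n]+in[\vartheta_e]+O(\jp n^8\cD).$$
The choice $n=-e$ gives $[\vartheta_e]=O(\cD)$. By induction,
$$[\vartheta_n]=O(\jp n^9\cD),\qquad[u_n]=bn+O(\jp n^9\cD),\qquad b:=[u_a]/a\in\C .$$
By \eqref{Taylor}, it remains to show that $b=O(\cD)$.

When $d_*(x)$ is small, \eqref{framing} says that $\sum_{|e|=a}(e+u_e(\bx))^6$ is real. Expanding and averaging, we get $\operatorname{Im}b=O(\cD)$. For the real part we apply \eqref{Taylor} to $\Phi(\by)=\widehat q(y)$. Since $q$ vanishes to second order on $\Lambda^*\setminus\{0\}$, we have $\sum_n\widehat q(n)=q(0)$ and $\sum_nn\cdot\nabla\widehat q(n)=-2q(0)$. Hence
$$-2q(0)\operatorname{Re}b+O(\cD)=\msum_{x}\Phi^X(\bx)=q(0)\lambda_X(\lambda_X-1)+\sum_{k\ne0}q(k)|c_k(\delta_X)|^2 ,$$
and the right side is $O(\cD)$ by the definition of $\cD$.
\end{proof}

\subsubsection*{Step 3. \textit{An approximate crystal.}}

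\begin{lemma}\label{lem_phi}
There is $r_0>0$ such that, for small $h$, there exists a smooth, real, normalized, $C_6$-invariant function $\phi$ supported in $|x|\le h^{1/3}$ with the following properties. Let $\rho_0=\sum_{n\in\Lambda}\phi_n^2$ and $V=W*\rho_0-W*\rho_0(0)$. Then $c|x|^2\le V(x)\le C|x|^2$ for $|x|\le r_0$, and
$$(-h^2\Delta+V)\phi=e_0\phi+\zeta,\qquad\zeta\perp\phi,\qquad ch\le e_0\le Ch,$$
with $\|\phi\|_{H^4}\le h^{-C}$ and $\|\zeta\|_{H^2}=O(h^\infty)$. Finally, for every $f\in H^1$ orthogonal to $\phi$,
\begin{equation}
\int_{B(0,h^{1/3})}h^2|\nabla f|^2+V|f|^2\ge\frac32e_0\int_{B(0,h^{1/3})}|f|^2 .
\label{oscillator}
\end{equation}
\end{lemma}

\begin{proof}
The function $\Delta\widehat{w_s}=\Delta w_\flat-\Delta W$ is $O(\jp x^{-3})$. Its Fourier transform has compact support and vanishes on all of $\Lambda^*$. By Poisson's formula,
$$\sum_n\Delta W(n)=\sum_n\Delta w_\flat(n)=\sum_{n\ne0}|n|^{-3}=:4\varpi^2>0 .$$
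Let $\nu$ be a $C_6$-invariant probability measure on $|x|\le h^{1/3}$ and let $V_\nu=\sum_nW*\nu(\cdot-n)$. By symmetry,
$$V_\nu(x)-V_\nu(0)=(\varpi^2+O(h^{1/3}))|x|^2+O(|x|^3).$$
Take the positive ground state of $-h^2\Delta+V_\nu$ in a small fixed disc $B(0,r_0)$, with Dirichlet conditions. Multiply it by a radial cut-off at scale $h^{1/3}$, equal to one for $|x|\le h^{1/3}/2$, and normalize. This gives a function $\phi_\nu$. The map $\nu\mapsto\phi_\nu^2$ is weakly continuous, so it has a fixed point $\phi^2$ by Schauder's theorem.

The remaining claims are the standard harmonic approximation and Agmon estimates \cite{HS}, which are uniform in $\nu$. The ground state and its derivatives are $O(h^\infty)$ where the cut-off acts, and $e_0=(2\varpi+o(1))h$. After the scaling $x=\sqrt h\,y$, the disc in \eqref{oscillator} has radius $h^{-1/6}\to\infty$, the potential is $(1+o(1))h\varpi^2|y|^2$ on it, and $\phi$ converges to the ground state of the harmonic oscillator. The best constant in \eqref{oscillator} is therefore $(4\varpi+o(1))h$.
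\end{proof}

For a framed configuration $X$ we define
$$P=\sum_{x\in X}\kb{\phi_\bx}{\phi_\bx},\qquad\cR=\sum_{x\in X}\kb{\zeta_\bx}{\phi_\bx}+\kb{\phi_\bx}{\zeta_\bx}.$$
The supports are disjoint, so $P$ is a projector. With $P^\perp=1-P$, we have $P\cR P=P^\perp\cR P^\perp=0$ and $\|\cR\|=O(h^\infty)$. For $X=\Lambda$ we write $P_0$ and $\cR_0$.

Let $D(\rho,\rho')=\miint W(x-y)\,d\rho(x)\,d\rho'(y)$ and $\rho^{(2)}(x,y)=\rho_\gamma(x)\rho_\gamma(y)-|\gamma(x,y)|^2\ge0$. By \eqref{split},
\begin{equation}
2\cB(\gamma)=D(\rho_\gamma,\rho_\gamma)-\miint w_\flat(x-y)|\gamma(x,y)|^2+\miint w_s(x-y)\rho^{(2)}(x,y).
\label{B}
\end{equation}
The last term vanishes for $P_0$, and
\begin{equation}
\cF(P_0)=h^2\|\nabla\phi\|^2_{L^2}+\tfrac12D(\rho_0,\rho_0)-\sw .
\label{FP0}
\end{equation}

\subsubsection*{Step 4. \textit{A lower bound for arbitrary states.}}

Let $r\le\min(1/200,r_0/4,r_1/16)$ be a constant, to be fixed below. A periodic family of discs $B_j=B(p_j,2r)$ is \emph{admissible} for a state of density $\rho$ if
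\begin{enumerate}
\item[(a)] $|p_j-p_k|\ge1/5$ for $j\ne k$;
\item[(b)] $\int_{B(p_j,r)}\rho\ge2/3$ and $m_j:=\int_{B_j}\rho\le4/3$;
\item[(c)] every $x$ with $\int_{B(x,r)}\rho\ge4/5$ and $\int_{B(x,1/4)}\rho\le6/5$ belongs to some $B_j$.
\end{enumerate}
Let $x_j=m_j^{-1}\int_{B_j}x\rho(x)\,dx$ be the centers of mass. By (b) we have $|x_j-p_j|\le3r/2$. Hence $X=\{x_j\}$ is a configuration, possibly empty, and $B(x_j,r/2)\subset B_j$.

\begin{lemma}\label{lem_lower}
One can choose $r$ such that the following holds for small $h$. Let $\gamma\in\cP_{\rm per}$ and let $X$ be the set of centers of mass of an admissible family, with any framing. Then
\begin{equation}
\cF(\gamma)-\mtr(\cR\gamma)\ge\cF(P_0)+c\,\cN,\qquad\cN:=\cD(X)+\mtr\big((h-h^2\Delta)P^\perp\gamma P^\perp\big).
\label{lower}
\end{equation}
\end{lemma}

\begin{proof}
Write $\rho=\rho_\gamma$ and $\phi_j=\phi_{\bx_j}$. Let $b_j=\int_{B_j}|x-x_j|^2\rho$. We call $B_j$ \emph{narrow} if $b_j\le\epsilon$ and \emph{wide} otherwise. We shall choose $r$, then $\epsilon$, then $h$. Constants $C_r$ may depend on $r$ but not on $\epsilon$, and $o(1)$ is meant at fixed $r$ and $\epsilon$. Define $\pi x=x_j$ if $x$ lies in a narrow disc $B_j$, and $\pi x=x$ otherwise.

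\smallskip
\noindent\textit{The classical part.} Let $\bar\rho$ be the image of $\rho$ under $\pi$, and define two nonnegative even measures by
$$\int f\,dg=\miint f(\pi x-\pi y)\rho^{(2)}(x,y),\qquad\int f\,d\nu=\miint f(\pi x-\pi y)|\gamma(x,y)|^2 .$$
The mass of $\nu$ is $\mtr\gamma^2\le1$. Lemma \ref{lem_classical} applies with
$$S=\sum_{k\ne0}|c_k(\bar\rho)|^2\delta_k+(1-\widehat\nu(\xi))\,d\xi\ge0 .$$
Set $\Theta=\int q\,d(g+S)$. Since $\widehat q(0)-\widehat q(z)\ge c\min(1,|z|^2)$, we have
\begin{equation}
\int q\,dg+\fint|\widehat\kappa*(\bar\rho-1)|^2+\int\min(1,|z|^2)\,d\nu+\mtr(\gamma-\gamma^2)\le C\Theta .
\label{Theta}
\end{equation}
In particular $\miint\1_{|x-y|\le1/4}\,\rho^{(2)}\le C\Theta$.

We drop the last term of \eqref{B}. Because $|x-\pi x|\le4r$ and $w_\flat$ is constant on $B(0,r_1)$,
$$|w_\flat(x-y)-w_\flat(\pi x-\pi y)|\le Cr\,\1_{|\pi x-\pi y|\ge r_1/2}.$$
The exchange term in \eqref{B} is therefore $\int w_\flat\,d\nu+O(r\Theta)$. Next,
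$$D(\bar\rho,\bar\rho)-\int w_\flat\,d\nu=\int W\,dg-\int\widehat{w_s}\,d\nu\ge\sum_{n\in\Lambda}W(n)-\sw+c_1\Theta,$$
by Lemma \ref{lem_classical} and $|\widehat{w_s}|\le\widehat{w_s}(0)=\sw-W(0)$. We can thus fix $r$ so that
\begin{equation}
\cF(\gamma)\ge h^2\mtr(-\Delta\gamma)+\tfrac12D(\rho,\rho)-\tfrac12D(\bar\rho,\bar\rho)+\tfrac12\sum_{n\in\Lambda}W(n)-\sw+\tfrac{c_1}4\Theta .
\label{rounded}
\end{equation}

\smallskip
\noindent\textit{Comparison of $\bar\rho$ with $\delta_X$.} Let $O$ be the complement of $\bigcup B_j$. We claim that
\begin{equation}
\fint\1_O\,\rho+\msum_j|m_j-1|+\msum_{j\ \rm wide}b_j\le C_r\Theta .
\label{bad}
\end{equation}
Let $x\in O$ and recall that $\int|\gamma(x,y)|^2dy=\rho(x)-\rho_{\gamma-\gamma^2}(x)$. By (c) there are two cases. If $\int_{B(x,1/4)}\rho>6/5$, then $\int_{B(x,1/4)}\rho^{(2)}(x,y)\,dy\ge\rho(x)/5$. If $\int_{B(x,r)}\rho<4/5$, then
$$\rho_{\gamma-\gamma^2}(x)+\int_{|y-x|\ge r}|\gamma(x,y)|^2dy\ge\rho(x)/5,$$
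and $|\pi x-\pi y|\ge r/2$ in this integral. Together with \eqref{Theta}, this bounds the first term of \eqref{bad}. For the second we use
$$m_j(m_j-1)=\iint_{B_j\times B_j}\rho^{(2)}-\iint_{B_j\times B_j^c}|\gamma|^2-\int_{B_j}\rho_{\gamma-\gamma^2}.$$
After summation, the part $B_j\times O$ is at most $\fint\1_O\rho$, and the rest is controlled by \eqref{Theta}. For the third, $\pi$ is the identity on a wide disc, and
$$2m_jb_j=\iint_{B_j\times B_j}|x-y|^2\big(\rho^{(2)}+|\gamma|^2\big).$$
This proves \eqref{bad}.

Put $\beta=\bar\rho-\delta_X$. The measure $\rho\1_{B_j}-m_j\delta_{x_j}$ has neither mass nor dipole moment. Hence, for every Schwartz function $f$,
\begin{equation}
|f*\beta|\le C_f\,\jp\cdot^{-3}*\Big(\1_O\rho+\sum_j|m_j-1|\delta_{x_j}+\sum_{j\ \rm wide}b_j\delta_{x_j}\Big).
\label{beta}
\end{equation}
We deduce that
\begin{equation}
\cD(X)\le C_r\Theta .
\label{DTheta}
\end{equation}
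Indeed $|\lambda_X-1|=|\fint\beta|\le C_r\Theta$. The function $\widehat\kappa*(\delta_X-1)$ is bounded, so its square is at most $|\widehat\kappa*(\bar\rho-1)|^2+C|\widehat\kappa*\beta|$. Finally $\kappa$ is Lipschitz, so for $x\in B_j$ and $y\in B_k$
$$q(x_j-x_k)\le2q(\pi x-\pi y)+C|\pi x-x_j|^2+C|\pi y-x_k|^2 .$$
We integrate this against $\rho(x)\rho(y)=\rho^{(2)}+|\gamma|^2$, sum over $0<|x_j-x_k|\le3/2$, and use \eqref{Theta} and \eqref{bad}.

\smallskip
\noindent\textit{The spreading of the charges.} Let $s_j=\rho\1_{B_j}-m_j\delta_{x_j}$ if $B_j$ is narrow and $s_j=0$ otherwise. Put
$$\sigma_j=s_j+\delta_{x_j}-\phi_j^2,\qquad\tau_j=\int|x-x_j|^2d|\sigma_j|,\qquad s=\sum_js_j,\qquad\sigma=\sum_j\sigma_j .$$
The measures $s_j$ and $\sigma_j$ have neither mass nor dipole moment. Since $\rho=\bar\rho+s$ and $\delta_X+s=\rho_P+\sigma$,
\begin{multline*}
\tfrac12D(\rho,\rho)-\tfrac12D(\bar\rho,\bar\rho)\\
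=D(\beta,s)+\tfrac12D(\sigma,\sigma)+\tfrac12\big[D(\rho_P,\rho_P)-D(\delta_X,\delta_X)\big]+D(\rho_P,\sigma).
\end{multline*}
By Taylor's formula, \eqref{bad} and \eqref{beta}, we have $|D(\beta,s)|\le C_r\epsilon\Theta$ and $|D(\sigma,\sigma)|\le C\msum\tau_j^2$. The bracket is the pair sum of
$$\Phi(y,\omega)=\iint\big(W(y+\omega z'-z)-W(y)\big)\phi(z)^2\phi(z')^2\,dz\,dz',$$
for which $\|\Phi\|_\cG=o(1)$. By \eqref{pair2} and \eqref{DTheta}, it equals $D(\rho_0,\rho_0)-\sum_nW(n)+o(1)\Theta$. For the last term we apply \eqref{pair1} to $\Phi(\by)=W*\phi_\by^2$, with values in $C^2(\overline{B(0,1)})$. It shows that $W*\rho_P$ may be replaced by $V_j:=V_{\bx_j}$ near $x_j$:
$$D(\rho_P,\sigma)\ge\msum_{j\ \rm narrow}\int_{B_j}V_j\rho-\lambda_X\int V\phi^2-C_r\Big(\Theta\msum\tau_j^2\Big)^{1/2}.$$

\smallskip
\noindent\textit{The kinetic energy.} Define $\cV=V_j$ on narrow discs, $\cV=\min(V_j,\sqrt h)$ on wide discs and $\cV=\sqrt h$ on $O$. By \eqref{bad}, the wide discs have density at most $C_r\Theta/\epsilon$. Hence
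$$\fint\cV\rho=\msum_{j\ \rm narrow}\int_{B_j}V_j\rho+o(1)\Theta .$$
Let $K=-h^2\Delta+\cV$. We have $\cV=V_j$ on each disc $B(x_j,h^{1/3})$ and $\cV\ge ch^{2/3}$ outside of these discs. By Lemma \ref{lem_phi},
$$K-e_0=\cR+P^\perp(K-e_0)P^\perp,\qquad P^\perp KP^\perp\ge\tfrac32e_0P^\perp .$$
With $\cA=\mtr(KP^\perp\gamma P^\perp)$, this gives
$$\mtr(K\gamma)\ge e_0+\mtr(\cR\gamma)+\cA/3,\qquad\cA\ge c\mtr\big((h-h^2\Delta)P^\perp\gamma P^\perp\big).$$
Also $e_0-\lambda_X\int V\phi^2=h^2\|\nabla\phi\|_{L^2}^2+o(1)\Theta$. We insert all these bounds in \eqref{rounded} and use \eqref{FP0}:
\begin{equation}
\cF(\gamma)-\mtr(\cR\gamma)\ge\cF(P_0)+\Big(\frac{c_1}8-C_r\epsilon-o(1)\Big)\Theta+\frac\cA3-C_r\msum\tau_j^2 .
\label{almost}
\end{equation}

It remains to estimate $\tau_j$. For a wide disc, $\tau_j\le h^{2/3}$. For a narrow one, let $n_j=\langle\phi_j,\gamma\phi_j\rangle$, let $\rho_\perp$ be the density of $P^\perp\gamma P^\perp$ and let $a_j=\int_{B_j}|x-x_j|^2\rho_\perp$. On $B_j$ we have
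$$\rho=n_j\phi_j^2+2\phi_j\operatorname{Re}(P^\perp\gamma\phi_j)+\rho_\perp,\qquad|P^\perp\gamma\phi_j|^2\le\rho_\perp .$$
Thus $\tau_j\le h^{2/3}(1-n_j)+2h^{1/3}\sqrt{a_j}+a_j$. We also know that $\tau_j\le2\epsilon$, whence
$$\tau_j^2\le Ch^{4/3}(1-n_j)+C(h^{2/3}+\epsilon)a_j .$$
Now $\msum_{j\ \rm narrow}a_j\le C\cA$, and
$$\msum_j(1-n_j)=\lambda_X-1+\mtr(P^\perp\gamma)\le C_r\Theta+C\cA/h .$$
Therefore $\msum\tau_j^2\le(C\epsilon+o(1))\cA+o(1)\Theta$. For $\epsilon$ and then $h$ small, \eqref{almost} and \eqref{DTheta} give \eqref{lower}.
\end{proof}

\subsubsection*{Step 5. \textit{The exact crystal.}}

Let $\cH^j$ be the space of real $C_6$-invariant functions $f$ such that $\jp x^{20}f\in H^j(\R^2)$.

\begin{lemma}\label{lem_psi}
For small $h$ there is $\psi\in\cH^4$, with $\|\psi-\phi\|_{\cH^4}=O(h^\infty)$, such that Theorem \ref{thm_main}(i) holds.
\end{lemma}

\begin{proof}
The norm of $\cH^j$ is equivalent to the $\ell^2$ norm of $\jp n^{20}\|f\|_{H^j(B(n,1))}$, $n\in\Lambda$. This weighted $\ell^2$ space is a convolution algebra contained in $\ell^1$, and $H^2$ is an algebra. Convolution with $w$ maps functions whose local $H^2$ norms are summable to functions whose local $H^2$ norms are bounded. It follows that the three expressions
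$$\sum_nf_n\langle g_n,u\rangle,\qquad\Big(w_1*\sum_nf_ng_n\Big)u,\qquad\sum_nf_n\,w*(g_nu)$$
are bounded trilinear maps from $(\cH^2)^3$ to $\cH^2$.

Let $v\in\cH^4$ be small, with $P_0v=0$. The Gram matrix of the functions $(\phi+v)_n$ is the convolution by $\delta_{n0}+\langle v,v_n\rangle$. Applying its inverse square root, we obtain orthonormal translates of a function $\psi(v)\in\cH^4$ which is analytic in $v$. The projector on their span is
$$\gamma_v=P_0+\gamma_v^{(1)}+\sum_n\kb{v_n}{v_n}-\sum_{n,m}\langle v_n,v_m\rangle\kb{\phi_n}{\phi_m}+O(\|v\|^3),$$
where $\gamma_v^{(1)}=\sum_n\kb{v_n}{\phi_n}+\kb{\phi_n}{v_n}$. We want to solve
$$J(v):=P_0^\perp(1-\gamma_v)F_{\gamma_v}(\phi+v)=0 .$$
The map $J$ takes values in $\cH^2\cap\ker P_0$, and its second derivative is bounded by $h^{-C}$ on a ball of radius $h^C$.

We have
\begin{equation}
F_{P_0}=-h^2\Delta+W*\rho_0-\sw P_0+\big[w_s*\rho_0-w_s(x-y)P_0(x,y)\big].
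\label{Fock0}
\end{equation}
The bracket is a nonnegative operator which annihilates every $\phi_n$. Hence $F_{P_0}\phi=\mu_0\phi+\zeta$ with $\mu_0=e_0+W*\rho_0(0)-\sw$. This gives $J(0)=\zeta$ and $J'(0)=L$, where
$$Lv=P_0^\perp\big((F_{P_0}-\mu_0)v+\Sigma(\gamma_v^{(1)})\phi\big),$$
$$\Sigma(\gamma_v^{(1)})\phi=2\phi\;w_1*\sum_n(\phi v)_n-(w*\phi^2)v-\sum_n\phi_n\,w*(\phi v_n).$$
The operator $L$ is symmetric, and
$$\cF(\gamma_{tv})-\mtr(\cR_0\gamma_{tv})=\cF(P_0)+t^2\langle v,Lv\rangle+O(t^3).$$
For small $t$ the discs $B(n,2r)$, $n\in\Lambda$, are admissible for $\gamma_{tv}$. By symmetry, their centers of mass are the points of $\Lambda$. Lemma \ref{lem_lower} therefore gives $\langle v,Lv\rangle\ge ch\|v\|_{L^2}^2$.

We need this invertibility in the weighted spaces. Let $\tilde L=LP_0^\perp+P_0$, acting on real $C_6$-invariant functions, so that $\tilde L\ge ch$. The operator $\tilde L+h^2\Delta$ is bounded by $h^{-C}$ on $L^2$, $\cH^0$ and $\cH^2$. It is the sum of a multiplication operator and of an integral operator whose kernel is supported in $\big||x|-|y|\big|\le1$ and satisfies Schur's test with constant $h^{-C}$. For $\chi=\jp{tx}^{20}$ with $0<t\le1$, we infer
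$$\|\chi\tilde L\chi^{-1}-\tilde L\|_{H^1\to L^2}\le t\,h^{-C}.$$
We take for $t$ a large power of $h$ and sum a Neumann series. This bounds $\tilde L^{-1}$ on $\cH^0$ by a power of $h^{-1}$. By elliptic regularity, $\|L^{-1}\|_{\cH^2\to\cH^4}\le h^{-C}$.

Since $J(0)=O(h^\infty)$, the map $v\mapsto v-L^{-1}J(v)$ is a contraction on a small ball and has a fixed point $v=O(h^\infty)$. Set $\psi=\psi(v)$ and $\gt=\gamma_v$. As $\|\gt-P_0\|<1$, the operator $P_0^\perp$ is injective on the range of $1-\gt$. We conclude that
\begin{equation}
(1-\gt)F_{\gt}\psi=0,
\label{SCF}
\end{equation}
so $\gt$ commutes with $F_{\gt}$.

Let us finally locate the gap. As $h\to0$, the function $V$ converges uniformly to
$$\sum_n\big(W(x-n)-W(n)\big)\ge-W_0(0)-3\sum_{n\ne0}w_>(n).$$
Here we have used $W_0\ge0$, and Poisson's formula for $\widehat{W_0}$. We have $\sw=W_0(0)+2$ and $\sum_{n\ne0}w_>(n)\le\sum_{n\ne0}e^{-\pi|n|^2}/(\pi|n|^2)<1/10$. By \eqref{Fock0}, the operator $F_{P_0}-\cR_0$ equals $\mu_0$ on the range of $P_0$ and is at least $\mu_0+3/2$ on its complement. It differs from $F_{\gt}$ by $O(h^\infty)$ in norm. Thus $F_{\gt}$ has a gap of length at least one, and the spectral projector below the gap is close to $P_0$. This projector commutes with $\gt$ and is at distance less than one from it, so the two coincide. Recall from \eqref{EF} that $F_{\gt}=H_{\gt}+\sw$.
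\end{proof}

\subsubsection*{Step 6. \textit{The exact crystal is the only minimizer.}}

The term $\mtr(\cR\gamma)$ in \eqref{lower} is very small, but it is of first order in $\gamma-P$ and cannot be absorbed by $\cN$. We now remove it by a change of variables.

Let $X$ be a framed configuration. For $f\in\cH^4$, define $A_f:\ell^2(X)\to L^2(\R^2)$ by $A_fc=\sum_xc_xf_\bx$. By Schur's test, $\|(1-\Delta)A_f\|\le C\|f\|_{\cH^4}$. Put $P_f=A_fA_f^*$, so that $P_\phi=P$, and
$$G=A_\psi^*A_\psi,\qquad\Pi=A_\psi G^{-1}A_\psi^* .$$
Here $\|G-1\|=O(h^\infty)$, and $\Pi$ is the projector on the span of the $\psi_\bx$. It satisfies $\|(1-\Delta)(\Pi-P)\|=O(h^\infty)$. Kato's unitary operator \cite{Kato}
$$U=\big(1+(\Pi-P)(2P-1)\big)\big(1-(\Pi-P)^2\big)^{-1/2}$$
is periodic, and
\begin{equation}
UPU^*=\Pi,\qquad\|(1-\Delta)(U-1)\|+\|(1-\Delta)(U^*-1)\|=O(h^\infty).
\label{unitary}
\end{equation}

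\begin{lemma}\label{lem_fixed}
For every $\gamma\in\cP_{\rm per}$ there is a framed configuration $X$ which is the set of centers of mass of a family of discs admissible for $\gamma'=U^*\gamma U$.
\end{lemma}

\begin{proof}
Call $p$ a \emph{peak} if $\int_{B(p,r)}\rho_\gamma\ge3/4$ and $\int_{B(p,1/4)}\rho_\gamma\le5/4$. Two peaks cannot be at a distance between $2r$ and $1/5$. Being at distance less than $2r$ is therefore an equivalence relation on peaks. We choose, periodically, one point $p_j$ in each class. Let $x_j^0$ be the center of mass of $\rho_\gamma$ in $B_j=B(p_j,2r)$.

Consider the periodic families $X=(x_j)$ with $|x_j-x_j^0|\le h$. They form a compact convex set of finite dimension. We take $\omega_j^6=\Psi(x_j)/|\Psi(x_j)|$ for those $j$ for which $|\Psi|\ge1/2$ in the configuration $(x_j^0)$, and $\omega_j=1$ for the others. This is a framing, and $U$ depends continuously on $X$.

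For a disc $B$ of radius at most one, \eqref{unitary} gives $\|\1_B(U-1)\|_{\gS_2}+\|\1_B(U^*-1)\|_{\gS_2}=O(h^\infty)$. Hence
$$\int_B|\rho_{\gamma'}-\rho_\gamma|\le O(h^\infty)\Big(1+\min\Big\{\int_B\rho_\gamma,\int_B\rho_{\gamma'}\Big\}\Big).$$
The discs $B_j$ are thus admissible for $\gamma'$, and the centers of mass of $\rho_{\gamma'}$ lie within $h$ of the $x_j^0$. They depend continuously on $X$. Brouwer's theorem provides a fixed point.
\end{proof}

Fix $\gamma$ and such an $X$. Write $\cD=\cD(X)$ and $Q=\gamma'-P$, and let $\cN$ be the quantity in \eqref{lower} for the state $\gamma'\in\cP_{\rm per}$.

\begin{lemma}\label{lem_compare}
We have $\cF(\gamma)-\cF(\gt)=\cF(\gamma')-\mtr(\cR\gamma')-\cF(P_0)+O(h^\infty)\cN$.
\end{lemma}

\begin{proof}
The functional $\cF$ is quadratic. We expand $\cF(\gamma)$ at $P_\psi$ and $\cF(\gamma')$ at $P$, and use $\gamma-\Pi=UQU^*$:
\begin{align}
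\cF(\gamma)-\cF(\gamma')+\mtr(\cR\gamma')={}&\big[\cF(P_\psi)-\cF(P)\big]+\mtr\big(F_{P_\psi}(\Pi-P_\psi)\big)\nonumber\\
&+\mtr(MQ)+\big[\cB(\gamma-P_\psi)-\cB(Q)\big],
\label{four}
\end{align}
with $M=U^*F_{P_\psi}U-F_P+\cR$.

For $f=\phi$ or $\psi$, let $F^f$ be the operator $F_{P_0}$ or $F_{\gt}$. Define the following functions on $\cG$:
$$\Phi_f(\by)=\tfrac12\big\langle f,\Sigma(\kb{f_\by}{f_\by})f\big\rangle,\qquad\ell_f(\by)=\langle f_\by,F^ff\rangle,$$
$$\Xi_f(\by)=\Sigma(\kb{f_\by}{f_\by})f-\ell_f(\by)f_\by\in L^2(\R^2),\qquad\eta(\by)=\langle\psi,\psi_\by\rangle-\langle\phi,\phi_\by\rangle .$$
They have the invariances required in Lemma \ref{lem_pair}. The function $f_\by(z)$ and its first two derivatives in $\by$ are bounded by $C\|f\|_{\cH^4}\jp{z-y}^{-18}$, and $F^ff\in\cH^2$. Hence $\Phi_f$, $\ell_f$ and $\Xi_f$ have norm $\|\cdot\|_\cG$ at most $h^{-C}$. By multilinearity, $\Phi_\psi-\Phi_\phi$, $\Xi_\psi-\Xi_\phi$ and $\eta$ have norm $O(h^\infty)$. We now estimate the four terms of \eqref{four}.

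\smallskip
\noindent\textit{First term.} We have
$$\cF(P_f)=\lambda_Xh^2\|\nabla f\|_{L^2}^2+\msum_x\sum_y\Phi_f(\bx^{-1}\by)-\frac\sw2 .$$
Applying \eqref{pair2} to $\Phi_\psi-\Phi_\phi$ and using $|\lambda_X-1|\le\cD$, we get
$$\cF(P_\psi)-\cF(P)=\cF(\gt)-\cF(P_0)+O(h^\infty)\cD .$$

\smallskip
\noindent\textit{Second term.} The entries of $G-1$ are $\eta(\bx^{-1}\by)$, and $\eta$ vanishes on $\Lambda$. By \eqref{pair2} for $\eta^2$,
\begin{equation}
\|G-1\|_2=O(h^\infty)\sqrt\cD .
\label{Gram}
\end{equation}
The function $-h^2\Delta f+\sum_n\Xi_f(n)$ equals $\zeta$ for $f=\phi$. It vanishes for $f=\psi$, by \eqref{SCF}. Let $L_f$ be the matrix $(L_f)_{yx}=\ell_f(\bx^{-1}\by)$. Then
\begin{equation}
(F_P-\cR)A_\phi=A_\phi L_\phi+Z_\phi,\qquad F_{P_\psi}A_\psi=A_\psi L_\psi+Z_\psi,
\label{residual}
\end{equation}
where the column of $Z_f$ with index $x$ is the function $\Xi_f^X(\bx)$ moved by $\bx$. By \eqref{pair1},
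\begin{equation}
\|Z_f\|_2\le h^{-C}\sqrt\cD,\qquad\|Z_\psi-Z_\phi\|_2=O(h^\infty)\sqrt\cD .
\label{Z}
\end{equation}
Since $\Pi-P_\psi=A_\psi(G^{-1}-1)A_\psi^*$, we find
$$\mtr\big(F_{P_\psi}(\Pi-P_\psi)\big)=-\mtr\big((G-1)L_\psi\big)+\mtr\big((G^{-1}-1)A_\psi^*Z_\psi\big).$$
The first trace is $O(h^\infty)\cD$ by \eqref{pair2} for $\eta\,\ell_\psi$. The same holds for the second, by \eqref{Gram} and \eqref{Z}.

\smallskip
\noindent\textit{Third term.} The kernel of $P_\psi-P$ is $O(h^\infty)\jp{x-y}^{-3}$. Hence $\|\Sigma(P_\psi-P)\|=O(h^\infty)$, while $\|\Sigma(P)\|\le h^{-C}$. With \eqref{unitary}, this gives $\|M\|=O(h^\infty)$. By \eqref{residual},
$$P^\perp MP=U^*(1-\Pi)Z_\psi G^{-1}A_\psi^*U-P^\perp Z_\phi A_\phi^*,$$
so $\|P^\perp MP\|_2=O(h^\infty)\sqrt\cD$ by \eqref{Z}.

Let $Q_+=P^\perp\gamma'P^\perp$ and $Q_-=P(1-\gamma')P$. The diagonal blocks of $Q$ are $Q_+$ and $-Q_-$. From $0\le\gamma'\le1$ we get $Q^2\le Q_++Q_-$, and we have $\mtr Q_-=\lambda_X-1+\mtr Q_+$. Thus
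\begin{equation}
\|Q\|_2^2\le\mtr(Q_++Q_-)\le C\cN/h .
\label{Q}
\end{equation}
It follows that $\mtr(MQ)=O(h^\infty)\cN$.

\smallskip
\noindent\textit{Fourth term.} By \eqref{LT} and $w_1\in L^1$, the quadratic form $\cB$ is bounded for the norm
$$\|Q\|_*^2=\fint\rho_Q^2+\|(1-\Delta)^{1/2}Q\|_2^2 .$$
The embedding $H^2\subset L^\infty$ gives, for periodic operators $A$ and $A'$,
\begin{equation}
\fint|\rho_{AA'}|^2\le C\|(1-\Delta)A\|^2\|A'\|_2^2 .
\label{density}
\end{equation}
Write $Q=Q_++PQ+(PQP^\perp)^*$. We use the Lieb-Thirring inequality for the density of $Q_+$ and \eqref{density} for the two other terms. We use $Q^2\le Q_++Q_-$ for the Sobolev norm. This yields $\|Q\|_*^2\le h^{-C}\cN$. Next,
$$\gamma-P_\psi-Q=(U-1)QU^*+Q(U^*-1)+A_\psi(G^{-1}-1)A_\psi^* .$$
By \eqref{unitary}, \eqref{Gram} and \eqref{density}, we obtain
\begin{equation}
\|\gamma-P_\psi-Q\|_*=O(h^\infty)\sqrt\cN .
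\label{close}
\end{equation}
Hence $\cB(\gamma-P_\psi)-\cB(Q)=O(h^\infty)\cN$.
\end{proof}

We can now conclude. Lemma \ref{lem_lower} applied to $\gamma'$ and Lemma \ref{lem_compare} give $\cF(\gamma)-\cF(\gt)\ge c\,\cN$ for $h$ small. By \eqref{Q} and \eqref{close},
\begin{equation}
\cF(\gamma)-\cF(\gt)\ge c\,\cD(X)+ch\,\|\gamma-P_\psi\|_2^2 .
\label{final}
\end{equation}
In view of \eqref{EF}, $\gt$ minimizes $\cE$ on $\cP_{\rm per}$. If $\gamma$ is another minimizer, then $\gamma=P_\psi$ and $\cD(X)=0$. In particular $X$ is not empty and $d\equiv0$. So $X$ is a rigid copy of $\Lambda$, and by \eqref{framing} its frames are aligned with the lattice. This proves (ii).

For (iii), note that $\dist_R(\gamma,z)\le\|\1_{B(z,R)}(\gamma-P_\psi)\|_{\gS_2}+\dist_R(P_\psi,z)$. The mean square of the first term is $\pi R^2\|\gamma-P_\psi\|_2^2$. The second is bounded by a constant $C_{R,h}$. There is $R_0$ such that $|\widehat\kappa*(\delta_X-1)|\ge\kappa(0)/2$ at distance larger than $R_0$ from $X$, so such points $z$ have density at most $C\cD(X)$. If $|z-x|\le R_0$ for some $x\in X$, then $\dist_R(P_\psi,z)\le\|\Phi^X(\bx)\|_{\gS_2}$ with $\Phi(\by)=\1_{B(0,R+R_0)}\kb{\psi_\by}{\psi_\by}$. By \eqref{pair1} and \eqref{final},
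\begin{equation}
\fint\dist_R(\gamma,z)^2\,dz\le C_{R,h}\big(\cF(\gamma)-\cF(\gt)\big).
\label{stability}
\end{equation}
This ends the proof of Theorem \ref{thm_main}.\qed

\section{Proof of Theorem \ref{thm_limit}}\label{sec_limit}

Here $h<h_0$ is fixed, constants may depend on $h$ and $\Omega$, and $o(\cdot)$ refers to $N\to\infty$. We write $e=\cE(\gt)$.

\subsubsection*{Step 1. \textit{Upper bound.}}

Choose a set $Y\subset\Lambda$ of $N$ points such that $Y+\mathsf H$ differs from $\Omega_N$ by a set of area $O(\sqrt N)$, and take $\gamma=\sum_{n\in Y}\kb{\psi_n}{\psi_n}$. By the decay of $\psi$, its kinetic and exchange energies per electron converge to those of $\gt$. With $b=\psi^2-\1_{\mathsf H}$, we have
$$\rho_\gamma-\1_{\Omega_N}=\sum_{n\in Y}b_n+(\1_{Y+\mathsf H}-\1_{\Omega_N}).$$
The Coulomb energy of the last term is $O(N^{3/4})$. The function $b$ has neither charge nor dipole moment, so the interaction of $b$ and $b_n$ is $O(\jp n^{-5})$. By Poisson's formula, the Coulomb energy of the sum is $\frac N2\sum_{k\in\Lambda^*\setminus\{0\}}|\widehat b(k)|^2/|k|+o(N)$, and $\widehat b(k)=c_k(\rho_{\gt})$ for these $k$. The cross term is $o(N)$ by the Cauchy-Schwarz inequality. Hence $I_N\le Ne+o(N)$.

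\subsubsection*{Step 2. \textit{Lower bound and convergence of the states.}}

Let $\gamma=\gamma_N$ satisfy $\cE_N(\gamma)=I_N+o(N)$, and put $f=\rho_\gamma-\1_{\Omega_N}$. By Step 1 and \eqref{LT}, each term of $\cE_N(\gamma)$ is $O(N)$, and so is $\int f^2$. The bound on the Coulomb energy gives, for every fixed $u\in C_c^\infty(\R^2)$,
\begin{equation}
\int u(x/\sqrt N)f(x)\,dx=O(N^{3/4}).
\label{neutral}
\end{equation}

Fix $0<\tau<1$ and a compact set $K\subset\Omega$ with $|\Omega\setminus K|\le\tau$. Choose smooth functions with $\chi_0^2+\eta_0^2=1$, where $\chi_0$ has compact support in $\Omega$ and equals one near $K$. Let $\chi$ and $\eta$ be their dilates by $\sqrt N$. By \eqref{neutral}, $\int\eta^2\rho_\gamma\le\tau N+o(N)$.

We localize the three terms of the energy. By the IMS formula, the kinetic energy of $\gamma$ is that of $\chi\gamma\chi$ plus that of $\eta\gamma\eta$, up to $o(N)$. Since $1-\chi(x)^2\chi(y)^2\le\eta(x)^2+\eta(y)^2$, the exchange energy of $\gamma$ exceeds that of $\chi\gamma\chi$ by at most
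$$\iint w(x-y)\eta(x)^2|\gamma(x,y)|^2\le h^2\tr(-\Delta\,\eta\gamma\eta)+C\int\eta^2\rho_\gamma .$$
For the direct term we use $\widehat w\ge\widehat{w_1}\ge0$ and
$$1-\chi(x)^2\chi(y)^2-\sqrt{1-\chi(x)^4}\sqrt{1-\chi(y)^4}=O(|x-y|^2/N).$$
Altogether,
\begin{multline}
\cE_N(\gamma)\ge h^2\tr(-\Delta\,\chi\gamma\chi)+\frac12\iint w_1(x-y)(\chi^2f)(x)(\chi^2f)(y)\\
-\frac12\iint w(x-y)|(\chi\gamma\chi)(x,y)|^2-C\tau N-o(N).
\label{inner}
\end{multline}

We now embed $\chi\gamma\chi$ in a periodic state. Take a sublattice $\cL$ of $\Lambda$ with a cell $\Gamma$ of area $O(N)$ which contains the $\sqrt N$-neighborhood of $\Omega_N$. Let $\eta_\cL$ be the periodic extension of the restriction of $\eta$ to $\Gamma$, and
$$\gamma^\#=\sum_{\ell\in\cL}(\chi\gamma\chi)^\ell+\eta_\cL\big((1-t)\gt+t\gamma_1\big)\eta_\cL .$$
Here $\gamma_1$ is either zero or the free Fermi sea of density two. By \eqref{neutral}, we can choose $\gamma_1$ and $0\le t=o(1)$ such that $\mtr\gamma^\#=1$. Then $\gamma^\#\in\cP_\cL$.

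Write the direct term of $\cF(\gamma^\#)$, together with the constant $-\sw/2$, as a quadratic form in $\rho_{\gamma^\#}-1$. On $\Gamma$ this function is $\chi^2f+\eta^2(\rho_{\gt}-1)+o(1)$. The first part of $\gamma^\#$ contributes to $|\Gamma|\cF(\gamma^\#)$ the three main terms of \eqref{inner}, up to $o(N)$. The second part contributes $(|\Gamma|-N)e+O(\tau N)+o(N)$. Up to $o(N)$, the cross terms come from the set where $\chi\eta\ne0$, whose area is at most $\tau N$. They are $O(\sqrt\tau N)$ by the Cauchy-Schwarz inequality. Therefore
$$|\Gamma|\big(\cF(\gamma^\#)-e\big)\le\cE_N(\gamma)-Ne+C\sqrt\tau N+o(N).$$
The left side is nonnegative by \eqref{final}. Since $\tau$ is arbitrary, $I_N/N\to e$.

The left side is then at most $C\sqrt\tau N+o(N)$. For large $N$ we have $\dist_R(\gamma,z)=\dist_R(\gamma^\#,z)$ for all $z\in\sqrt NK$, and on this set we apply \eqref{stability}. On the rest of $\Omega_N$ we use $\dist_R(\gamma,z)^2\le2\int_{B(z,R)}\rho_\gamma+C_R$ and $\int\rho_\gamma^2=O(N)$. We obtain
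$$\limsup_{N\to\infty}\frac1N\int_{\Omega_N}\dist_R(\gamma_N,z)^2\,dz\le C_R\sqrt\tau,$$
and we let $\tau\to0$.\qed

\end{document}
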